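\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\der}{{\mathrm d}}
\newcommand{\geod}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\aabs}[1]{\lVert #1 \rVert}

\title[Travel time tomography on elastic Finsler surfaces]{The geodesic ray transform and travel time tomography on non-trapping elastic Finsler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the geodesic ray transform is injective, and that lens data determine a conformal factor, on non-trapping reversible Finsler surfaces with strictly convex boundary whose slowness curves are algebraic and satisfy a condition on the complex Gauss map. No symmetry is assumed, conjugate points are allowed, and the dependence on the base point is only smooth. Both results also hold locally near a strictly convex boundary point. The condition holds for generic planar stiffness tensor fields. Hence pressure wave travel times determine the density of a convex non-trapping planar body with known generic anisotropic stiffness.
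\end{abstract}

\maketitle

\section{Introduction}

Can the wave speed in an anisotropic body be recovered from travel times when the rays are allowed to focus? Pressure waves follow the geodesics of a Finsler norm~$F$, and a change of density multiplies~$F$ by a positive function. The question is thus whether boundary measurements of geodesics determine a conformal factor. Its linearization asks whether the geodesic ray transform $\geod f(\gamma)=\int_\gamma f\,\der s$ is injective.

Ilmavirta and M\"onkk\"onen~\cite{IM} answered the linear question for reversible Finsler norms which are spherically symmetric and satisfy a Herglotz condition. They reduce to two dimensions and separate variables, so the symmetry is essential to their proof. Dimension two is delicate. The local method of Uhlmann and Vasy~\cite{UV} does not apply, conjugate points cause instability~\cite{MSU}, and a smooth positive weight can destroy injectivity even for straight lines~\cite{Bo}.

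We remove the symmetry, and solve the non-linear problem as well, for a class of Finsler surfaces which includes those of generic planar elasticity. What replaces the symmetry is that the slowness curves are algebraic. Their complex points form a complex surface. We show that the solution of the relevant transport equation continues into this surface, where a residue expresses the unknown function through that solution. A Carleman estimate then shows that both vanish.

\subsection{The main theorems}

Let~$M$ be a compact connected surface with smooth boundary, and let~$F$ be a smooth reversible Finsler norm on a slightly larger open surface. The slowness curve $O_x\subset T_x^*M$ is the unit circle of the dual norm. We call~$F$ \emph{algebraic} if there is a smooth real function $P(x,\xi)$, polynomial in the covector~$\xi$, such that
\[
P=0\quad\text{and}\quad N:=\partial_\xi P\neq0\qquad\text{on every }O_x.
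\]
The vector~$N$ is parallel to the ray with slowness~$\xi$.

Consider the complex covectors~$\xi$ for which $P(x,\xi)=0$ and $N(x,\xi)$ is not a complex multiple of a real vector. Two connected components of this set are adjacent to~$O_x$, one on each side. Let~$D_x$ be their union. We say that the \emph{Gauss condition} holds at~$x$ if for every $\kappa\in\C^2$ which is not a multiple of a real covector
\begin{equation}
\label{eq:gauss}
\text{there is $\xi\in D_x$ with}\quad \kappa\cdot N(x,\xi)=0\quad\text{and}\quad\xi\cdot N(x,\xi)\neq0.
\end{equation}
All pairings are complex bilinear. Roughly speaking, every non-real direction is the direction of a complex ray of finite speed. We call~$F$ \emph{admissible} if it is reversible and algebraic and the Gauss condition holds in~$M$ outside a finite set~$\Sigma$.

The surface is non-trapping if every geodesic reaches~$\partial M$ in finite time. The lens data assign to each inward direction at~$\partial M$ the exit point, the exit direction and the length of its geodesic.

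\begin{theorem}
\label{thm:global}
Let~$F$ be admissible and let $(M,F)$ be non-trapping with strictly convex boundary.
\begin{enumerate}[label=(\roman*)]
\item The geodesic ray transform is injective on $L^2(M)$.
\item Let $\varphi\in C^\infty(M)$. If~$\partial M$ is strictly convex for $e^\varphi F$, and~$F$ and $e^\varphi F$ have the same lens data, then $\varphi=0$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{thm:local}
Let~$F$ be admissible and let~$\partial M$ be strictly convex at~$x_0$.
\begin{enumerate}[label=(\roman*)]
\item If $f\in L^2(M)$ integrates to zero over almost all short geodesics joining boundary points near~$x_0$, then $f=0$ near~$x_0$.
\item If $\varphi\in C^\infty(M)$, and~$F$ and $e^\varphi F$ give the same distances between boundary points near~$x_0$, then $\varphi=0$ near~$x_0$.
\end{enumerate}
\end{theorem}

A positive definite planar stiffness tensor~$c$ has the Christoffel matrix $\Gamma_{il}(\xi)=\sum_{j,k}c_{ijkl}\xi_j\xi_k$. We call~$c$ \emph{separated} if $\Gamma(\xi)$ has distinct eigenvalues for all real $\xi\neq0$. A separated stiffness tensor field and a density define the Finsler norm of pressure (qP) waves; see section~\ref{sec:elastic}.

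\begin{theorem}
\label{thm:elastic}
Let $M\subset\R^2$. Among the smooth separated stiffness tensor fields on~$M$ there is an open and dense set for which the qP norm is admissible for every smooth positive density. Fix a field in this set. If two densities make~$M$ non-trapping and strictly convex and give the same qP lens data, then they are equal.
\end{theorem}

\begin{remark}
The generic condition is explicit: outside a finite set, one binary form of degree eight should have simple roots. It holds for the anisotropic media with square symmetry in remark~\ref{rem:square}, however weak the anisotropy. Such media can be small perturbations of any conformally Euclidean metric, so the theorems do cover surfaces with conjugate points.
\end{remark}

\begin{remark}
We recover one scalar function, not the whole stiffness tensor. The Gauss condition fails for Riemannian metrics, because two complex directions are attained only at infinity. We do not know whether the theorems hold for every separated elastic medium. They do not contain the theorem of~\cite{IM}, where the norm need not be algebraic.
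\end{remark}

\subsection{Related results}

On simple Riemannian surfaces the ray transform and the conformal problem were treated by Mukhometov~\cite{Mu}, and boundary rigidity by Pestov and Uhlmann~\cite{PU}. For simple Finsler metrics see~\cite{Iv,AD} on the linear problem and Lam and Zhou~\cite{LZ} on conformal rigidity. Simplicity excludes conjugate points. They are allowed under convexity assumptions in dimensions three and higher~\cite{UV,SUV}, and on surfaces which are real analytic~\cite{MST} or spherically symmetric~\cite{IM}.

The closest earlier work is the recent preprint~\cite{Surf} on local and global lens rigidity and tensor tomography on Riemannian surfaces. The preprint~\cite{Tens} treats tensor tomography on simple Riemannian manifolds by a holomorphic extension in the fibre variables followed by a second local theorem, and our proof has the same two stages. We have seen only excerpts of these two preprints and use no result from them. To our knowledge, theorems~\ref{thm:global} and~\ref{thm:local} are the first results of their kind for a generic class of smooth elastic Finsler surfaces.

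Ilmavirta, Saksala and Schl\"uter~\cite{ISS} study planar elastic travel time tomography for elliptic anisotropy, where the geometries are Riemannian. The algebraic geometry of slowness surfaces was used to recover stiffness tensors in~\cite{dHILV}.

Several of our tools come from Riemannian geometry. Our complex surface is an analogue of the transport twistor space of Bohr and Paternain~\cite{BP}, and the map~$\beta$ below is an analogue of the blow-down maps of~\cite{BMP}. Commuting a fibrewise projection with the geodesic vector field, and transferring holomorphic first integrals by the scattering relation, are ideas from~\cite{PU}. There the fibres are discs. Ours have further boundary components where no data are available, and lemma~\ref{lem:ucp} is designed to cope with this.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} introduces the complex surface and collects facts about convexity and holomorphic functions. Section~\ref{sec:main} derives theorems~\ref{thm:global} and~\ref{thm:local} from three lemmas, which are proved in section~\ref{sec:lemmas}. Section~\ref{sec:elastic} deals with elasticity and proves theorem~\ref{thm:elastic}.

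\section{Preliminaries}
\label{sec:prelim}

In local arguments~$B$ is a small coordinate disc centred at the origin, which we shrink when needed. We write $p^\perp=(-p_2,p_1)$ and $p\wedge q=p^\perp\cdot q$. We regard~$SM$ as the bundle of directions, locally $B\times S^1$.

\subsection{The complexified geodesic vector field}

Put $v=(\cos\theta,\sin\theta)$ and $L(x,\theta)=F(x,v)$. The geodesics, parametrized by Euclidean length, are the orbits of
\begin{equation}
\label{eq:X}
X=v\cdot\partial_x+\lambda\,\partial_\theta,\qquad
\lambda=\frac{v^\perp\cdot\partial_xL-v\cdot\partial_x\partial_\theta L}{L+\partial_\theta^2L}.
\end{equation}
The unit speed flow is generated by~$X/L$.

The covector $\xi=Lv+(\partial_\theta L)v^\perp$ parametrizes~$O_x$. It solves $P=0$ and $N\cdot v^\perp=0$, and this system is non-degenerate because~$O_x$ has non-zero curvature. Hence~$\xi$, $L=\xi\cdot v$ and~$\lambda$ extend holomorphically in $\zeta=\theta+iy\in\C/2\pi\Z$ to a strip $\abs{y}<4a$, smoothly in~$x$. We use~\eqref{eq:X} on the whole strip and call the set $y=0$ the \emph{edge}.

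Define
\[
Z=\{(x,\xi)\in B\times\C^2: P=0,\ \operatorname{Im}(\bar N_1N_2)\neq0\},\qquad
H=N\cdot\partial_x-\partial_xP\cdot\partial_\xi.
\]
The fibres of~$Z$ are Riemann surfaces. In a holomorphic fibre coordinate~$\zeta$ we have $H=N\cdot\partial_x+b\,\partial_\zeta$ with coefficients holomorphic in~$\zeta$. The fields~$H$ and~$\partial_{\bar\zeta}$ commute, and with their conjugates they form a frame. By the Newlander--Nirenberg theorem~$Z$ is a complex surface whose holomorphic functions are the fibrewise holomorphic solutions of $Hu=0$. The word holomorphic without ``fibrewise'' refers to this structure.

The sets $0<\pm y<4a$ are open subsets of~$Z$. There $N=hv$ and $\xi\cdot N=hL$ with $h\neq0$, and $H=hX$ on fibrewise holomorphic functions. Replacing~$F$ by $\widetilde F=e^\varphi F$ adds $(\xi\wedge\der\varphi)/(L+\partial_\theta^2L)$ to~$\lambda$. Since $\partial_\theta\xi=(L+\partial_\theta^2L)v^\perp$, the new geodesic vector field corresponds to
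\begin{equation}
\label{eq:Htilde}
\widetilde H=H+(\xi\wedge\der\varphi)\,N^\perp\cdot\partial_\xi.
\end{equation}
This gives a second complex structure~$\widetilde Z$ on the same manifold.

\subsection{Convexity}

A \emph{barrier} at~$x_0$ is a smooth function~$r$ near~$x_0$ such that $r(x_0)=0$, $\der r\neq0$, and $(r\circ\gamma)''(0)<0$ for the geodesic~$\gamma$ tangent to $\{r=0\}$ at $\gamma(0)=x_0$. Every geodesic through~$x_0$ then meets $\{r<0\}$ arbitrarily near~$x_0$.

\begin{lemma}
\label{lem:barrier}
Let $(M,F)$ be reversible and non-trapping with strictly convex boundary. Every non-empty compact $K\subset M$ has a point~$x_0$ with a barrier~$r$ such that $r\geq0$ on~$K$ near~$x_0$.
\end{lemma}

\begin{proof}
Suppose not. Let~$M_1$ be a slightly larger surface with the same properties and put $Y=M_1\setminus K$. We claim that if~$\alpha$ is a path of small diameter in~$Y$, then the geodesic chords from~$\alpha(0)$ to~$\alpha(s)$ lie in~$Y$.

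Otherwise take the first chord which meets~$K$. Use polar normal coordinates $(t,\vartheta)$ at~$\alpha(0)$ in which this chord has $\vartheta=0$. Its ends are away from~$K$, and the preceding chords sweep one of its sides. So in a thin closed box along the chord we may assume that~$K$ lies in $\{\vartheta\geq0\}$ and avoids the ends of the box. For fixed~$\mu$ and small $\eps>0$, the function $\vartheta-\eps e^{\mu t}$ attains its minimum over this part of~$K$ in the interior of the box. The rays are geodesics, so a geodesic graph $\vartheta(t)$ satisfies $\abs{\vartheta''}\leq C\abs{\vartheta'}$ when $\abs{\vartheta'}\leq1$. For $\mu>C$ the function minus its minimum is therefore a barrier. This contradiction proves the claim.

Thus small arcs in~$Y$ are homotopic in~$Y$ to their chords. Suppose that~$Y$ has a non-contractible loop. The infimum of length in its free homotopy class is positive. A minimizing sequence can be taken to consist of geodesic polygons with a fixed number of short sides, and to converge. The limit is a closed geodesic, since otherwise cutting a corner would take the length below the infimum. This is impossible. Hence a component of~$Y$ which contains a circle of~$\partial M_1$ is simply connected, and so it is a compact disc. It is then all of~$M_1$, and~$K$ is empty.
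\end{proof}

\begin{lemma}
\label{lem:jet}
Under the assumptions of theorem~\ref{thm:local}(ii), $\varphi$ vanishes to infinite order on~$\partial M$ near~$x_0$, and the short geodesics of the two norms near~$x_0$ have the same lens data.
\end{lemma}

\begin{proof}
If the first claim fails, consider the lowest normal derivative of~$\varphi$ which does not vanish identically on a small boundary arc. Near a point where it is non-zero, $\varphi$ has a strict sign in the interior of~$M$. The unique $F$-minimizer between two nearby boundary points runs through the interior. Their distance therefore strictly decreases if $\varphi<0$ and strictly increases if $\varphi>0$, a contradiction. The derivatives of the boundary distance give the tangential parts of the initial and final unit covectors. These determine the directions, since the norms agree at the boundary.
\end{proof}

\subsection{Holomorphic functions}

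We use three known results.

\begin{lemma}[Siu~\cite{Siu} and Cartan's extension theorem]
\label{lem:siu}
A holomorphic function on an open subset of a fibre of~$Z$ extends holomorphically to a neighbourhood of that subset in~$Z$.
\end{lemma}

In particular, a fibre coordinate over $x=0$ extends to a fibre coordinate~$c$ with $Hc=0$. In the coordinates $(x,c)$ the field~$H$ acts on fibrewise holomorphic functions as $N\cdot\partial_x$. This is an elliptic operator in the plane with a holomorphic parameter~$c$.

\begin{lemma}[E.~E.~Levi]
\label{lem:levi}
Let~$\rho$ be a smooth real function on a complex surface with $\der\rho(p)\neq0$, whose Levi form is negative on the complex tangent line at~$p$. A holomorphic function on the side $\rho<\rho(p)$ near~$p$ extends to a neighbourhood of~$p$ without increasing the supremum of its modulus.
\end{lemma}

Let $\mathcal E\subset\C^2$ be a smooth totally real surface. Nearby points are uniquely of the form $e+in$ with $e\in\mathcal E$ and $n\in T_e\mathcal E$. We call $(e,n/\abs{n},\abs{n})$ their polar coordinates. A \emph{wedge at} $(e_0,n_0)$ consists of the points with $n\neq0$ whose polar coordinates lie in a neighbourhood of $(e_0,n_0/\abs{n_0},0)$.

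A holomorphic function on a wedge has \emph{slow growth} if it is locally $O(\abs{n}^{-k})$ for some~$k$. It then has a distributional boundary value, which determines it and does not depend on the smooth manner of approach. On~$Z$ we use the same term with~$y$ in place of~$\abs{n}$.

\begin{lemma}[{Edge of the wedge theorem; \cite{BCT}, \cite[Chapter V]{BCH}}]
\label{lem:eow}
Let $n_\pm\in T_{e_0}\mathcal E$ be linearly independent. Suppose that holomorphic functions of slow growth on wedges at $(e_0,n_\pm)$ have the same boundary value. If~$n_0$ is a combination of~$n_\pm$ with positive coefficients, then this is also the boundary value of a holomorphic function of slow growth on a wedge at $(e_0,n_0)$.
\end{lemma}

We also need a case of the propagation theorem of Hanges and Treves~\cite{HT}, which has a short proof.

\begin{lemma}
\label{lem:prop}
Let $r\in C^\infty(B)$ with $r(0)=0$ and $\der r\neq0$, and let~$D$ be a connected open subset of the fibre of~$Z$ over~$0$. Let~$W$ be holomorphic on the part $r<0$ of a neighbourhood of~$D$. If~$W$ extends holomorphically across one point of~$D$, then it extends to a neighbourhood of~$D$.
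\end{lemma}

\begin{proof}
Near any point of~$D$ choose holomorphic coordinates $(c,z)$ with $\abs{c}<3$ and $D=\{z=0\}$. We can arrange that $\{r<0\}$ contains $\{\abs{c}\leq2,\ \abs{z-t}\leq\eta t\}$ for a fixed $\eta>0$ and all small $t>0$. Write $W=\sum_jW_j(c)(z-t)^j$. Then $\abs{W_j}\leq C_t(\eta t)^{-j}$ for $\abs{c}\leq2$.

If~$W$ extends across $(c_0,0)$ with $\abs{c_0}<1$, then also $\abs{W_j}\leq C^{j+1}$ near~$c_0$, uniformly in~$t$. By the two constants theorem the radius of convergence for $\abs{c}\leq1$ is at least $C^{-1}t^{1-\omega}$, with~$C$ and $\omega>0$ independent of~$t$. This exceeds~$2t$ for small~$t$. Thus the set of points across which~$W$ extends is open and closed in~$D$.
\end{proof}

\section{Proof of the main theorems}
\label{sec:main}

The proof rests on three lemmas. The first solves the transport equation on one side of the edge, and the second continues first integrals across a barrier. The third is a unique continuation principle, and only it uses the Gauss condition. Their proofs are postponed to section~\ref{sec:lemmas}.

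Let~$\mathcal A$ be the Hilbert space of series $\sum_k G_ke^{ik\zeta}$ with $\sum_ke^{4a\abs{k}}\abs{G_k}^2<\infty$. Its elements are holomorphic in $\abs{y}<2a$.

\begin{lemma}
\label{lem:solve}
The following hold if~$B$ is small.
\begin{enumerate}[label=(\alph*)]
\item There is a linear operator~$E$ on $L^2(B;\mathcal A)$ such that $u=EG$ is fibrewise holomorphic in $0<y<a$, solves $Xu=G$, and satisfies
\[
\sup_{0\leq y<a}\aabs{u(\cdot,\cdot+iy)}_{H^s(B\times S^1)}\leq C_s\aabs{G}_{H^s(B;\mathcal A)},\qquad s=0,1,2,\dots
\]
\item There is a holomorphic map $\beta\colon B\times\{0<y<a\}\to\C^2$, smooth up to the edge, with the following properties near each point~$z$ of the edge. It embeds the local space of orbits of~$X$ as a totally real surface~$\mathcal E$. The vector $J=\partial_\theta\beta\in T\mathcal E$ is non-zero and turns with non-zero speed along orbits. The polar coordinates of~$\beta$ form a smooth chart up to the edge, so~$\beta$ is locally a biholomorphism onto a wedge at $(\beta(z),J(z))$.
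\end{enumerate}
\end{lemma}

By (b) and the mean value inequality in the wedges, a square integrable holomorphic function has slow growth.

\begin{lemma}
\label{lem:extend}
Let $r=x_2$ be a barrier at~$0$, and let $W\in L^2(B\times S^1)$ satisfy $XW=0$. Suppose that over $\{r<0\}$ it is the boundary value of a holomorphic function of slow growth on $\{r<0,\ 0<y<a\}$. Then for a smaller disc~$B'$ and some $a'>0$ that function extends holomorphically to $B'\times\{0<y<a'\}$, with slow growth and boundary value~$W$.
\end{lemma}

For the third lemma let~$r$ be any smooth function with $r(0)=0$ and $\der r\neq0$. Let $m\in\{0,1\}$ and put
\[
\mathcal Yf=(\xi\cdot N)f\quad\text{if }m=0,\qquad \mathcal Yf=\xi\wedge\der f\quad\text{if }m=1.
\]
A \emph{potential} of~$f$ on an open subset of~$Z$ is a vector-valued function~$U$ which is locally~$L^2$, is fibrewise holomorphic, vanishes over $\{r<0\}$ and solves
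\begin{equation}
\label{eq:potential}
HU=A\,\mathcal Yf.
\end{equation}
Here the \emph{weight}~$A$ is smooth, fibrewise holomorphic and nowhere zero.

\begin{lemma}
\label{lem:ucp}
Let the Gauss condition hold at~$0$, and let $f\in H^m(B)$ vanish in $\{r<0\}$. Assume the following.
\begin{enumerate}[label=(\alph*)]
\item There is a potential of~$f$ near each point of $\{0\}\times D_0$.
\item There are potentials~$U^\pm$ on $B\times\{0<\pm y<a'\}$ which are continuous up to the edge as $H^1(B)$-valued functions of~$\zeta$. Their weights~$A^\pm$ are smooth and non-zero up to the edge.
\item There is a smooth invertible matrix~$\mathcal G$ on the edge such that $U^-=\mathcal GU^+$ for all~$x$, and $A^-=\mathcal GA^+$ for $x=0$.
\end{enumerate}
Then $f=0$ near~$0$.
\end{lemma}

We combine these into two local statements. In both, $F$ is admissible, $r$ is a barrier at $x_0\in M$, and we choose coordinates with $x_0=0$ and $r=x_2$.

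\begin{lemma}
\label{lem:linear}
Let $f\in L^2(B)$ and $U\in L^2(B\times S^1)$ be real and satisfy $XU=Lf$. If they vanish over $\{r<0\}$ and outside~$M$, then they vanish over a neighbourhood of~$x_0$.
\end{lemma}

\begin{proof}
Let $u=E(Lf)$. On the edge $W=U-u$ solves $XW=0$. Over $\{r<0\}$ it is the boundary value of the holomorphic $L^2$-function~$-u$. By lemma~\ref{lem:extend}, $U=W+u$ extends fibrewise holomorphically to $0<y<a'$ over a smaller disc~$B'$. Its Fourier coefficients~$U_k$ therefore decay exponentially in $L^2(B')$ as $k\to-\infty$. Since~$U$ is real, the same holds as $k\to+\infty$.

So~$U$ extends to a two-sided strip, where $HU=(\xi\cdot N)f$. For $y\neq0$ this equation is elliptic in~$x$. Together with Cauchy's formula this shows that~$U$ is holomorphic in~$\zeta$ with values in $H^1_{\mathrm{loc}}(B')$.

Let $\Omega\subset B'$ be the largest open set over which~$U$, and hence~$f$, vanishes. It is non-empty. Suppose that it does not contain the connected set $B'\setminus\Sigma$. Then some disc in~$\Omega$ has a boundary point $x_*\in B'\setminus(\Omega\cup\Sigma)$. This point is in~$M$, so the Gauss condition holds there. We apply lemma~\ref{lem:ucp} at~$x_*$ with $m=0$, taking this disc as the side $r<0$. Assumptions (b) and (c) hold with $\mathcal G=1$.

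Near any point of $\{x_*\}\times D_{x_*}$ the equation $Hu=(\xi\cdot N)f$ has a fibrewise holomorphic $L^2$-solution, by ellipticity in the coordinates $(x,c)$; see step~1 in section~\ref{sec:solve}. A potential with weight one exists near a point exactly when the restriction of~$u$ to the side $r<0$ extends holomorphically across that point. By lemma~\ref{lem:prop} the set of such points is open and closed in~$D_{x_*}$. It meets both components, so (a) holds.

Thus $f=0$ near~$x_*$. There~$U$ is holomorphic on the half-strips and vanishes on open subsets of them, so $U=0$. This contradicts $x_*\notin\Omega$.
\end{proof}

\begin{lemma}
\label{lem:nonlinear}
Let $\widetilde F=e^\varphi F$, and let~$\Phi$ be a smooth map, defined on the directions near~$x_0$, which carries the unit speed flow of~$F$ to that of~$\widetilde F$. If $\varphi=0$ and $\Phi=\mathrm{id}$ over $\{r<0\}$ and outside~$M$, then the same holds over a neighbourhood of~$x_0$.
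\end{lemma}

\begin{proof}
Let~$\beta$ be the map of lemma~\ref{lem:solve}(b) for~$\widetilde F$. Then $W=\beta\circ\Phi$ solves $XW=0$ and equals~$\beta$ over $\{r<0\}$, where $Z=\widetilde Z$. By lemma~\ref{lem:extend} it extends $Z$-holomorphically to $B'\times\{0<y<a'\}$. The extension is smooth up to the edge because its boundary value is smooth. Put $U^+=W-\beta$. By~\eqref{eq:Htilde},
\[
HU^+=(\widetilde H-H)\beta=A^+\,\xi\wedge\der\varphi,\qquad A^+=N^\perp\cdot\partial_\xi\beta,
\]
and $A^+\neq0$ for small~$y$. Define $U^-(x,\zeta)=\overline{U^+(x,\bar\zeta)}$ and likewise~$A^-$.

Let $\Omega\subset B'$ be the largest open set over which~$\varphi$ and~$U^+$ vanish. Suppose that it does not contain $B'\setminus\Sigma$, and choose a disc and a point~$x_*$ as in the previous proof. We verify the assumptions of lemma~\ref{lem:ucp} at~$x_*$ with $m=1$ and $f=\varphi$. We already have~(b).

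Over~$x_0$ the map~$\Phi$ is the identity. If~$B'$ was chosen small, then $B'\times S^1$ is covered by finitely many open sets, each contained with its image under~$\Phi$ in a small flow box of~$\widetilde F$. In such a box $\beta=b\circ\pi$, where $\pi$ takes values in~$\R^2$ and labels the orbits. The complex $2\times2$ matrix~$\der b$ is invertible because~$\mathcal E$ is totally real. On the edge
\[
U^+=\mathcal M\,(\pi\circ\Phi-\pi),
\]
where~$\mathcal M$ is the average of~$\der b$ over a short segment and is invertible. The last factor is real, so $U^-=\overline{\mathcal M}\mathcal M^{-1}U^+$.

Over~$x_*$ we have $U^+=0$ and hence $\mathcal M=\der b$. There $\overline{\mathcal M}\mathcal M^{-1}$ is the complex linear map which acts as conjugation on~$T\mathcal E$. It does not depend on the box, and it maps $A^+\in T\mathcal E$ to~$A^-$. A partition of unity now gives~(c) near~$x_*$.

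By lemma~\ref{lem:siu} the map $\xi\colon D_{x_*}\to\C^2$ has a $\widetilde Z$-holomorphic extension~$\widetilde\eta$. Over our disc~$\widetilde\eta$ is also $Z$-holomorphic. Near a point over~$x_*$ with small $y>0$ the map~$\beta$ is invertible, and $\widetilde\eta\circ\beta^{-1}\circ W$ continues~$\widetilde\eta$ from the disc $Z$-holomorphically. By lemma~\ref{lem:prop} a continuation~$\eta$ exists along that whole component of~$D_{x_*}$. Now $\eta-\widetilde\eta$ is a potential with weight $N^\perp\cdot\partial_\xi\widetilde\eta$, which equals $N^\perp\neq0$ over~$x_*$. Conjugation handles the other component, and (a) follows.

Hence $\varphi=0$ near~$x_*$. There~$U^+$ is holomorphic and so it vanishes, a contradiction. We conclude that $\varphi=0$ in~$B'$. Then~$\Phi$ commutes with the flow of~$F$ near~$x_0$. All orbits near~$x_0$ meet $\{r<0\}$, so $\Phi=\mathrm{id}$ there.
\end{proof}

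\begin{proof}[Proof of theorem~\ref{thm:local}]
A boundary defining function is a barrier at~$x_0$. Let~$g_t$ be the unit speed flow of~$F$. For each direction~$z$ near~$x_0$ there is a small~$t$, positive or negative, such that~$g_tz$ lies outside~$M$. The same~$t$ works in a neighbourhood of~$z$.

In (i) we may assume that~$f$ is real. Extend it by zero and set
\begin{equation}
\label{eq:U}
U(z)=\int_t^0f(g_sz)\,\der s.
\end{equation}
This is independent of~$t$ because $\geod f=0$ on the short geodesics. It belongs to~$L^2$, vanishes outside~$M$ and solves $XU=Lf$. Lemma~\ref{lem:linear} gives the claim.

In (ii), $\varphi$ extends smoothly by zero by lemma~\ref{lem:jet}. Let~$\widetilde g_t$ be the unit speed flow of $e^\varphi F$ and set
\begin{equation}
\label{eq:Phi}
\Phi(z)=\widetilde g_{-t}\,g_tz.
\end{equation}
This is independent of~$t$ because the lens data agree. It is smooth, intertwines the flows and is the identity outside~$M$. Lemma~\ref{lem:nonlinear} gives the claim.
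\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:global}]
Short geodesics minimize length, so in (ii) lemma~\ref{lem:jet} applies at every boundary point. Since~$M$ is non-trapping, \eqref{eq:U} and~\eqref{eq:Phi} define~$U$ and~$\Phi$ over a neighbourhood of all of~$M$.

In (i) let $K\subset M$ be the projection of the support of~$U$. In (ii) let~$K$ be the closure of the set over which $\varphi\neq0$ or $\Phi\neq\mathrm{id}$. Suppose that $K\neq\emptyset$. Lemma~\ref{lem:barrier} gives a point $x_0\in K$ with a barrier, and lemma~\ref{lem:linear} or~\ref{lem:nonlinear} shows that $x_0\notin K$. Hence $K=\emptyset$, and $f=0$ or $\varphi=0$ respectively.
\end{proof}

\section{Holomorphic extension and unique continuation}
\label{sec:lemmas}

\subsection{Solving the transport equation}
\label{sec:solve}

We use the following standard observation three times. Suppose that $\mathcal D\mathcal Q=I+\mathcal T$ near the origin, where~$\mathcal T$ maps~$H^s$ to~$H^{s+1}$ for all integers $s\geq0$. The functions may take values in a Hilbert space. Let $0\leq\chi\leq1$ be a cutoff equal to one near the origin. Since $H^1\subset L^4$, the norm of~$\chi\mathcal T$ on~$L^2$ is small if the support of~$\chi$ is small. Then $I+\chi\mathcal T$ is invertible on~$L^2$, and by induction on every~$H^s$. Therefore
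\begin{equation}
\label{eq:inverse}
\mathcal Q(I+\chi\mathcal T)^{-1}\quad\text{is a right inverse of $\mathcal D$ near the origin.}
\end{equation}
The construction preserves holomorphic dependence on a parameter, uniformly on compact sets.

\begin{proof}[Proof of lemma~\ref{lem:solve}]
By using an extension operator we may assume that $G\in H^s(\R^2;\mathcal A)$ is supported in a fixed disc.

\emph{Step 1: solutions away from the edge.}
Extend~$e^{i\zeta}$ from the fibre over~$0$ by lemma~\ref{lem:siu}. This gives a fibre coordinate~$c$ near each of the circles $y=\pm a$, in which~$X$ is the elliptic operator $v\cdot\partial_x$. Apply~\eqref{eq:inverse} to the operator whose symbol is the reciprocal of the principal symbol. We obtain solutions of $Xu^\pm=G$ which are holomorphic in~$\zeta$ near $y=\pm a$ and~$H^{s+1}$ in~$x$ near~$0$. The same argument works for~$H$ near any point of~$Z$.

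\emph{Step 2: Laurent splitting.}
Let~$\Pi$ be the projection to the Fourier modes $k\geq0$. We have $v\cdot\partial_x=e^{i\zeta}\partial+e^{-i\zeta}\bar\partial$ with $\partial=(\partial_1-i\partial_2)/2$. Hence
\[
[X,\Pi]u=e^{-i\zeta}\bar\partial u_0-\partial u_{-1}+Ru,\qquad R=[\lambda\partial_\theta,\Pi].
\]
The mode~$k$ of~$Ru$ is a sum of terms $\pm ij\lambda_{k-j}u_j$ with $\abs{k-j}=\abs{k}+\abs{j}$. Since~$\lambda$ is holomorphic in $\abs{y}<4a$,
\begin{equation}
\label{eq:R}
\aabs{Ru}_{H^s(B;\mathcal A)}\leq C_s\sum_j\abs{j}e^{-3a\abs{j}}\aabs{u_j}_{H^s(B)}.
\end{equation}
The function $g=(1-\Pi)u^++\Pi u^-$ is fibrewise holomorphic in $\abs{y}\leq a$, and
\[
Xg=G+[X,\Pi]u^--[X,\Pi]u^+.
\]

\emph{Step 3: removing the two modes.}
Work in a small strictly convex disc without conjugate points. For functions $\varrho_0,\varrho_{-1}$ supported near~$0$, let $w(x,\theta)$ be the integral of $\varrho_0+e^{-i\theta}\varrho_{-1}$ over the orbit of~$X$ through $(x,\theta)$. Then $Xw=0$, and $\varrho\mapsto w$ is bounded in~$H^s$.

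By the standard description of weighted normal operators~\cite{FSU}, each map $\varrho_l\mapsto w_j$ is a classical pseudodifferential operator of order~$-1$. Its principal symbol at the covector~$k$ is
\[
\abs{k}^{-1}\sum_{\theta:\ v(\theta)\cdot k=0}e^{i(l-j)\theta}.
\]
Its norm from~$H^s$ to~$H^{s+1}$ is controlled by finitely many derivatives of the weight~$e^{-ij\theta}$, so it grows at most polynomially in~$j$. For $j,l\in\{0,-1\}$ the symbol is $2\abs{k}^{-1}\delta_{jl}$, which is elliptic. By~\eqref{eq:inverse} we can choose $\varrho\in H^s$ linearly in~$G$ so that $w_j=u_j^--u_j^+$ near~$0$ for $j=0,-1$.

Since $X\Pi w=[X,\Pi]w$, we get
\[
X(g-\Pi w)=G+\mathcal TG,\qquad \mathcal TG=Ru^--Ru^+-Rw.
\]
The function $g-\Pi w$ is fibrewise holomorphic in $0<y<a$ and has the bounds required in~(a). By~\eqref{eq:R}, $\mathcal T$ maps $H^s(\R^2;\mathcal A)$ to $H^{s+1}(B;\mathcal A)$. A last application of~\eqref{eq:inverse} proves~(a).

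\emph{Step 4: first integrals.}
On polynomials in~$x$ the operator $v\cdot\partial_x$ is inverted by integrating in the first of the complex linear coordinates $(v\cdot x,v^\perp\cdot x)$. Starting from $(e^{i\zeta},v^\perp\cdot x)$ and correcting one Taylor term at a time, we find a polynomial~$\beta^0$ in~$x$ with coefficients in~$\mathcal A^2$ such that $X\beta^0=O(\abs{x}^4)$. At $x=0$ it satisfies
\[
\partial_\theta\beta^0=(ie^{i\zeta},0),\qquad v^\perp\cdot\partial_x\beta^0=(0,1).
\]
The function $G_\delta=\chi(x/\delta)X\beta^0$ tends to zero in~$H^3$ as $\delta\to0$. So~$EG_\delta$ tends to zero in~$C^1$ on the edge. For small~$\delta$ the map $\beta=\beta^0-EG_\delta$ is holomorphic over a neighbourhood of~$0$ and smooth up to the edge. The vectors $J=\partial_\theta\beta$ and $v^\perp\cdot\partial_x\beta$ are linearly independent over~$\C$ there, so~$\beta$ embeds the local orbit space as a totally real surface.

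Differentiating $X\beta=0$ gives $XJ=-v^\perp\cdot\partial_x\beta-(\partial_\theta\lambda)J$, so~$J$ turns with non-zero speed. Finally,
\[
\beta(x,\theta+iy)=\beta(x,\theta)+iyJ(x,\theta)+O(y^2).
\]
Thus $n/y$ is smooth and equals~$J$ on the edge. The polar coordinates of~$\beta$ are therefore smooth and have an invertible differential at the edge. This proves~(b).
\end{proof}

\subsection{Extension of first integrals}

We first extend near the directions tangent to the barrier, then along the open fibre, and finally uniformly down to the edge.

\begin{proof}[Proof of lemma~\ref{lem:extend}]
\emph{Step 1.}
The tangent directions are $\theta=0,\pi$. Let~$z(t)$ be the orbit through one of them at $x=0$. For small $t>0$ both~$z(\pm t)$ lie over $\{r<0\}$. By lemma~\ref{lem:solve}(b), $J(z(0))$ is a positive combination of the independent vectors $J(z(\pm t))$. The function $W\circ\beta^{-1}$ is holomorphic of slow growth on wedges in these two directions. Its two boundary values agree because~$W$ is constant on orbits.

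By lemma~\ref{lem:eow}, $W$ is near~$z(0)$ the boundary value of a holomorphic function of slow growth. Over $\{r<0\}$ this is the given function, by uniqueness of boundary values.

\emph{Step 2.}
By lemma~\ref{lem:prop}, $W$ now extends to a neighbourhood of $\{0\}\times\{0<y<a\}$. It remains to treat two rectangles $Q=[\theta_1,\theta_2]\times(0,a']$ on which $\abs{\sin\zeta}\geq c_0>0$. We may take~$a'$ as small as we like. For small~$x$ the extension is already known, with slow growth, near the left, right and top sides of~$Q$.

Put
\[
\rho=x_2+x_1^2-\sigma(\zeta),\qquad\sigma=\delta e^{\mu\theta}-\eps y^{-1/2},
\]
and let $S=\{(x,\zeta):\zeta\in Q,\ x_2\geq-s_0,\ \rho\leq s_0\}$. We will choose $\mu\geq1$ large, then~$a'$ and~$s_0$ small, and then $\delta>0$ with $\delta\mu^2e^{\mu\theta}\leq s_0$ on~$Q$. The number $\eps>0$ is arbitrary. On~$S$ we have
\begin{equation}
\label{eq:S}
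x_1^2,\ \abs{x_2},\ \eps y^{-1/2}\leq3s_0.
\end{equation}
So~$S$ is compact in~$Z$. The quantities $\sigma_\theta$, $\sigma_{\theta\theta}$ and $y\sigma_y$ are~$O(s_0)$ there, and $\abs{X\rho}\geq c_0/2$.

\emph{Step 3: the Levi form.}
The fields~$X$ and~$\partial_{\bar\zeta}$ span $T^{0,1}Z$. On such fields the Levi form is $\mathcal L(V,V')=V\overline{V'}\rho-[V,\overline{V'}]^{1,0}\rho$. The constants below do not depend on the parameters just introduced.

Since $\bar v=\cosh(2y)v-i\sinh(2y)v^\perp$, we have
\[
[\partial_\zeta,X]=\frac{\cosh(2y)X-\bar X}{i\sinh(2y)}+O(y)\partial_\theta.
\]
The fields $X$, $(X-\bar X)/y$ and~$\partial_\theta$ form a frame of the level sets of~$y$ up to the edge. The bracket $[X,\bar X]$ is tangent to these level sets and vanishes on the edge, so it is of the form $O(1)X+O(1)\bar X+O(y)\partial_\theta$. Also $\bar X\rho=X\rho+O(y)$ on~$S$. It follows that on~$S$
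\[
\mathcal L(\partial_{\bar\zeta},\partial_{\bar\zeta})=-\tfrac14(\sigma_{\theta\theta}+\sigma_{yy}),\qquad
\mathcal L(X,\partial_{\bar\zeta})=\frac{iX\rho}{2y}+O(1),\qquad
\mathcal L(X,X)=O(1).
\]
The complex tangent of a level set of~$\rho$ is spanned by $V=\partial_{\bar\zeta}+(\sigma_{\bar\zeta}/X\rho)X$. Hence
\begin{align*}
-4\mathcal L(V,V)&=\sigma_{\theta\theta}+\sigma_{yy}+\frac2y\sigma_y+O(\abs{\nabla\sigma}+\abs{\nabla\sigma}^2)\\
&\geq(\mu-C)\,\delta\mu e^{\mu\theta}+\big(\tfrac14-C(a'+s_0)\big)\,\eps y^{-5/2},
\end{align*}
where we used~\eqref{eq:S}. We fix the parameters so that this is positive, and so that the points of~$S$ above the three sides of~$Q$ lie where the extension is known.

\emph{Step 4: continuation.}
Let~$S'$ be the part of~$S$ where $x_2=-s_0$ or~$\zeta$ is on one of the three sides. By~\eqref{eq:S} and slow growth, $\abs{W}\leq C\eps^{-k}$ near~$S'$, with~$C$ and~$k$ independent of~$\eps$. We claim that~$W$ extends to $S\cap\{\rho<s\}$ with this bound for all $s\leq s_0$.

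For very negative~$s$ the set is empty, and the claim passes to increasing limits. Suppose it holds for some $s<s_0$. Then~$W$ extends with the same bound across each point of the compact set $S\cap\{\rho=s\}$. On~$S'$ this is known, and elsewhere it follows from lemma~\ref{lem:levi}. All extensions agree, since each is obtained by continuation from $\{x_2<0\}$ along lines in the $x_2$-direction. So the claim holds for a larger~$s$, and therefore for~$s_0$.

Let $\zeta\in Q$, $x_2\geq-s_0$ and $x_2+x_1^2\leq s_0/2$. With $\eps=s_0y^{1/2}/2$ we have $\rho(x,\zeta)<s_0$. Thus~$W$ extends over a fixed neighbourhood of $x=0$ and is $O(y^{-k/2})$. The boundary value of the extension is annihilated by~$X$ and equals the original~$W$ over $\{r<0\}$. Every orbit near $x=0$ meets that set, so the two agree near $x=0$.
\end{proof}

\subsection{Unique continuation}

A Carleman estimate bounds the potentials by~$f$ with a gain. A contour integral bounds~$f$ by the potentials without loss.

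\begin{proof}[Proof of lemma~\ref{lem:ucp}]
By the Birkhoff factorization of smooth loops~\cite[Chapter~8]{PS} we can write $\mathcal G(0,\cdot)=G_-^{-1}G_+$. Here~$G_\pm(\zeta)$ are holomorphic for $\pm y>0$, and smooth and invertible up to the edge; the diagonal factor is included in~$G_+$. Replace~$U^\pm$ and~$A^\pm$ by $G_\pm U^\pm$ and $G_\pm A^\pm$. This adds only a term of order zero in~$U^\pm$ to~\eqref{eq:potential}. Now $\mathcal G=I$ at $x=0$, and $A^\pm(0,\cdot)$ form one holomorphic function on the strip.

\emph{Step 1: contours.}
For $\kappa\in\C^2\setminus\{0\}$ and a potential with weight~$A$, define on the fibre over~$0$
\[
q(\zeta,\kappa)=A\,\frac{\xi\cdot N}{i\,\kappa\cdot N}\quad\text{if }m=0,\qquad
q(\zeta,\kappa)=A\,\frac{\xi\wedge\kappa}{\kappa\cdot N}\quad\text{if }m=1.
\]
This is meromorphic in~$\zeta$ and homogeneous of degree $m-1$ in~$\kappa$. Since $\xi\wedge N^\perp=\xi\cdot N$, in both cases it has a pole wherever $\kappa\cdot N=0\neq\xi\cdot N$.

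If~$\kappa$ is not a multiple of a real covector, then~\eqref{eq:gauss} provides a pole in~$D_0$. In this case let~$\gamma$ be a small circle around it and use a potential from~(a). Otherwise there is a pole on the edge. In this case let~$\gamma$ be the boundary of a thin strip $\abs{y}<y_0$ and use~$U^\pm$. In both cases $\kappa\cdot N\neq0$ on~$\gamma$, and there is a function~$\omega$, holomorphic on and inside~$\gamma$, such that
\begin{equation}
\label{eq:residue}
\oint_\gamma q(\zeta,\kappa)\,\omega(\zeta)\,\der\zeta\neq0.
\end{equation}
For each~$\kappa$ we also choose a pair of circles $\gamma'=\{y=\pm y_1\}$ with $0<y_1<a'$ on which $\kappa\cdot N\neq0$. On~$\gamma'$ we use~$U^\pm$.

These conditions are open in~$\kappa$. We obtain a finite smooth partition of unity $\pi_j(\kappa)$, homogeneous of degree zero, and data $\gamma_j,\gamma_j',\omega_j$ which work on the support of~$\pi_j$. All the contours are compact subsets of~$Z$.

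\emph{Step 2: the Carleman estimate.}
Let $\psi=\mu^{-1}(1-e^{-\mu(r+\abs{x}^2)})$ and $\nu=\der\psi(0)=\der r(0)$. Near the contours use the coordinates $(x,c)$, in which $H=N\cdot\partial_x$. We have $-\psi''(N,\bar N)=\mu\abs{N\cdot\nu}^2+O(1)$ at $x=0$, and $N\cdot\nu\neq0$. So for a large fixed~$\mu$ H\"ormander's bracket condition holds. By~\cite[Section~28.2]{Ho},
\[
\tau^{1/2}\aabs{e^{-\tau\psi}u}_{L^2}\leq C\aabs{e^{-\tau\psi}N\cdot\partial_xu}_{L^2}
\]
for large~$\tau$ and $u\in H^1$ supported near~$0$, uniformly in~$c$.

Let~$\chi$ be a cutoff supported in $\abs{x}<\delta$ and equal to one near~$0$. Put
\[
f_\tau=e^{-\tau\psi}\chi f,\qquad U_\tau=e^{-\tau\psi}\chi U,\qquad
\aabs{u}_s=\aabs{(\tau^2-\Delta_x)^{s/2}u}_{L^2(\R^2)}.
\]
Below~$C$ is independent of~$\delta$ and~$\tau$, and~$C_\delta$ and $c_\delta>0$ are independent of~$\tau$. The function~$\psi$ has a positive lower bound where $r\geq0$ and $\der\chi\neq0$. Hence all terms containing~$\der\chi$ are $O(e^{-c_\delta\tau})$.

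The potentials are locally~$H^1$ by ellipticity. Apply the Carleman estimate to the original potentials for each~$c$, integrate in~$c$, and use Cauchy's estimates in the fibres. Multiplication by~$G_\pm$ does not affect the result. Uniformly for~$\zeta$ on the contours we get
\begin{equation}
\label{eq:carleman}
\aabs{U_\tau}_0+\aabs{\partial_\zeta U_\tau}_0\leq C\tau^{-1/2}\aabs{f_\tau}_m+C_\delta e^{-c_\delta\tau}.
\end{equation}

\emph{Step 3: freezing the coefficients.}
Let~$k$ be the Fourier variable of~$x$ and put $\kappa=k-i\tau\nu$. We regard functions of~$\kappa$ as Fourier multipliers. Conjugate~\eqref{eq:potential} by~$e^{-\tau\psi}$ and freeze the coefficients at $x=0$. The main term is
\[
i(\kappa\cdot N)(U_\tau-qf_\tau).
\]
The remainder consists of operators in $(\partial_x,\tau)$ with coefficients~$O(\delta)$, of order one on~$U_\tau$ and of order~$m$ on~$f_\tau$, together with bounded multiples of~$U_\tau$ and $\partial_\zeta U_\tau$ and the terms containing~$\der\chi$. We cut the coefficients off to $\abs{x}<2\delta$ and apply~$\pi_j$. Its commutator with the first order operator is bounded on~$L^2$ by~$C_\delta$.

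Write
\[
\mathcal R=(\delta+C_\delta\tau^{-1/2})\aabs{f_\tau}_m+C_\delta e^{-c_\delta\tau}.
\]
On~$\gamma_j\cup\gamma_j'$ we have $\abs{\kappa\cdot N}\geq C^{-1}(\abs{k}+\tau)$ on the support of~$\pi_j$. With~\eqref{eq:carleman} this gives
\[
\aabs{\pi_j(U_\tau-qf_\tau)}_1\leq C\delta\aabs{\pi_jU_\tau}_1+C\mathcal R.
\]
Since $\aabs{\pi_jqf_\tau}_1\leq C\aabs{f_\tau}_m$, for small~$\delta$ we obtain on these contours
\begin{equation}
\label{eq:frozen}
\aabs{\pi_j(U_\tau-qf_\tau)}_1\leq C\mathcal R,\qquad
\aabs{\pi_jU_\tau}_1\leq C(\aabs{f_\tau}_m+\mathcal R).
\end{equation}

\emph{Step 4: closing the estimates.}
On the edge define
\[
\mathcal U^2=\int_{S^1}\aabs{U_\tau^+}_1^2\,\der\theta,\qquad
\mathcal J^2=\int_{S^1}\aabs{U_\tau^+-U_\tau^-}_1^2\,\der\theta.
\]
Because $\mathcal G=I$ at $x=0$, we have
\begin{equation}
\label{eq:jump}
\mathcal J\leq C(\delta+\tau^{-1})\,\mathcal U.
\end{equation}
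The negative Fourier modes of $\pi_jU_\tau^+$ on the edge are bounded by those on the upper circle of~$\gamma_j'$. The non-negative modes of $\pi_jU_\tau^-$ are bounded by those on the lower circle. Summing over~$j$ and using~\eqref{eq:frozen}, we find
\begin{equation}
\label{eq:edge}
\mathcal U\leq C(\mathcal J+\aabs{f_\tau}_m+\mathcal R).
\end{equation}

By Cauchy's theorem $\oint_{\gamma_j}U_\tau\omega_j\,\der\zeta$ vanishes if~$\gamma_j$ is a small circle. If~$\gamma_j$ bounds a strip, it is an integral of $U^+_\tau-U^-_\tau$ over the edge. In both cases its norm $\aabs{\cdot}_1$ is at most~$C\mathcal J$. By~\eqref{eq:residue} and homogeneity, $\abs{\oint_{\gamma_j}q\omega_j\,\der\zeta}\geq C^{-1}\abs{\kappa}^{m-1}$ on the support of~$\pi_j$. Integrating the first estimate in~\eqref{eq:frozen} and summing over~$j$ therefore gives
\begin{equation}
\label{eq:f}
\aabs{f_\tau}_m\leq C(\mathcal J+\mathcal R).
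\end{equation}

Choose~$\delta$ small and then~$\tau$ large. Estimates~\eqref{eq:jump} and~\eqref{eq:edge} give $\mathcal J\leq C\mathcal R$. Then~\eqref{eq:f} gives $\aabs{f_\tau}_m\leq C_\delta e^{-c_\delta\tau}$. Letting $\tau\to\infty$ shows that $\chi f=0$ where $\psi<c_\delta$, which is a neighbourhood of the origin.
\end{proof}

\section{Elastic travel time tomography}
\label{sec:elastic}

\subsection{Slowness curves}

Let~$c$ be a smooth separated stiffness tensor field on $M\subset\R^2$, extended smoothly to a neighbourhood, and let~$\rho>0$ be the density. The square root of the larger eigenvalue of $\rho^{-1}\Gamma(x,\xi)$ is the dual of a reversible Finsler norm~\cite{dHILS}, the qP norm. It is~$\rho^{1/2}$ times the norm for unit density. It is algebraic with $P=\det(\rho^{-1}\Gamma-I)$, since the eigenvalue is simple.

The Gauss condition is invariant under scaling, so we fix a point and take $\rho=1$. Then
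\[
P=1-T+Q,\qquad T=\operatorname{tr}\Gamma,\qquad Q=\det\Gamma.
\]
Put $\Delta=T^2-4Q$. The binary forms $T$, $Q$ and~$\Delta$ are positive for real $\xi\neq0$. We call~$c$ \emph{regular} if~$\Delta Q$ has eight distinct roots in~$\C P^1$.

\begin{lemma}
\label{lem:regular}
A regular separated stiffness tensor satisfies the Gauss condition.
\end{lemma}

\begin{proof}
Let~$\mathcal C$ be the projective quartic $\xi_0^4-\xi_0^2T+Q=0$. On its affine part $\xi\cdot N=2(T-2)$, and everywhere $4P=(T-2)^2-\Delta$. A point of the affine part with $N=0$ would thus give a multiple root of~$\Delta$. At infinity $\partial_\xi Q\neq0$. So~$\mathcal C$ is non-singular, hence connected, and the two cubic forms which homogenize~$N$ have no common zero on it. By B\'ezout's theorem the Gauss map $[N]\colon\mathcal C\to\C P^1$ has degree~$12$.

Take one of the two hemispheres of $\C P^1\setminus\R P^1$, and let~$D$ be the component of its preimage adjacent to the slowness curve~$O$. Apart from its points at infinity, $D$ is a component of~$D_x$. The Gauss map takes~$D$ properly onto the hemisphere with some degree~$d$. A collar of~$O$ covers a collar of~$\R P^1$ twice, so $d\geq2$. If $d=2$, then the union of~$D$, $O$ and the conjugate of~$D$ is compact and open. It is then all of~$\mathcal C$, and the Gauss map has degree two. Hence $d\geq3$.

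Let~$\kappa$ be as in~\eqref{eq:gauss}. For one choice of the hemisphere, the equation $\kappa\cdot N=0$ has~$d$ solutions in~$D$, counted with multiplicity. Call a solution bad if it is at infinity or satisfies $\xi\cdot N=0$. It suffices to show that the bad solutions have total multiplicity at most two.

At a finite bad solution~$\xi$ is parallel to~$\kappa$, $T(\xi)=2$ and $\Delta(\kappa)=0$. There are at most two such points. On their tangent line $P(s\xi)=(1-s^2)^2$, so they are not inflection points and each has multiplicity one.

At a solution at infinity Euler's identity shows that~$\xi$ is parallel to~$\kappa$, so $Q(\kappa)=0$. There is at most one such point. By regularity $\Delta(\kappa)=T(\kappa)^2\neq0$, so there are then no finite bad solutions. Choose complex linear coordinates with $\kappa=(0,1)$ and use the chart $\xi_2=1$. Here $Q=b\xi_1+O(\xi_1^2)$ with $b\neq0$, and the curve is $b\xi_1=T(\kappa)\xi_0^2+O(\xi_0^4)$. By Euler's identity the homogenized $\kappa\cdot N$ equals
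\[
2T(\kappa)\xi_0^2-b\xi_1+O(\xi_0^4)=T(\kappa)\xi_0^2+O(\xi_0^4).
\]
The multiplicity is two, as required.
\end{proof}

\begin{remark}
\label{rem:square}
In Voigt notation, a medium with square symmetry has $c_{11}=c_{22}$ and $c_{16}=c_{26}=0$ in its own axes. Assume that $b_1=c_{11}-c_{66}$ and $b_2=c_{12}+c_{66}$ are positive. Then~$T$ is a multiple of $\xi\cdot\xi$, and
\[
\Delta=b_1^2(\xi\cdot\xi)^2+4(b_2^2-b_1^2)\xi_1^2\xi_2^2,\qquad
Q=c_{11}c_{66}(\xi\cdot\xi)^2-(b_2^2-b_1^2)\xi_1^2\xi_2^2.
\]
The tensor is separated, and it is regular unless $b_1=b_2$, which is the isotropic case. The moduli and the axes may vary smoothly from point to point.
\end{remark}

\subsection{Generic media}

\begin{lemma}
\label{lem:codim}
Among the separated stiffness tensors, those which are not regular form a relatively closed semialgebraic set of codimension at least two.
\end{lemma}

\begin{proof}
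The set is defined by the vanishing of a discriminant, so only the codimension needs proof. A positive binary quartic with a multiple root is the square of a real quadratic form. Such quartics have codimension two.

Let~$\mathbf C$ be the positive definite $3\times3$ Voigt matrix of~$c$. The Cauchy--Binet formula gives $Q=w^t\operatorname{adj}(\mathbf C)w$ with $w=(\xi_2^2,\xi_1^2,-\xi_1\xi_2)$. The adjugate is a diffeomorphism of the positive definite matrices, so $c\mapsto Q$ is a submersion. Thus~$Q$ has a multiple root only in codimension two.

Put $z=\xi_1+i\xi_2$ and $z^*=\xi_1-i\xi_2$. A computation gives
\begin{align*}
p&:=\Gamma_{11}-\Gamma_{22}+2i\Gamma_{12}=p_0z^2+p_1zz^*+p_2z^{*2},\\
T&=t_0zz^*+\tfrac12(\bar p_1z^2+p_1z^{*2}),
\end{align*}
where
\begin{align*}
p_0&=\tfrac14(c_{11}+c_{22}+2c_{12})>0,& p_1&=\tfrac12(c_{11}-c_{22})+i(c_{16}+c_{26}),\\
t_0&=\tfrac12(c_{11}+c_{22})+c_{66},& p_2&=\tfrac14(c_{11}+c_{22}-2c_{12}-4c_{66})+i(c_{16}-c_{26}).
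\end{align*}
These are linear coordinates on the space of tensors. The form~$\Delta$ is the product of~$p$ and the form with conjugate coefficients in~$\xi$. We may assume that $p_1\neq0$, since $p_1=0$ has codimension two.

If~$\Delta$ has a multiple root, then either~$p$ has a double root or~$p$ is a multiple of a real form. These cases give $p_2=p_1^2/(4p_0)$ and $p_2=p_0p_1/\bar p_1$ respectively. If~$\Delta$ and~$Q$ have a common root, then~$p$ vanishes at one of the two conjugate roots of~$T$. There $z^*\neq0$, so this determines~$p_2$ as well. For fixed $(p_0,p_1,t_0)$ only finitely many values of $p_2\in\C$ are thus excluded, and the claim follows.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:elastic}]
Choose a Whitney stratification of the closed set in lemma~\ref{lem:codim}. By the transversality theorem, the fields which are transversal to it on~$M$ and on~$\partial M$ form an open and dense set in the $C^\infty$ topology. Since~$M$ is a compact surface, such a field is regular outside a finite set. By lemma~\ref{lem:regular} its qP norm is admissible for every density.

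Two densities~$\rho$ and~$\widetilde\rho$ give norms~$F$ and $e^\varphi F$ with $e^{2\varphi}=\widetilde\rho/\rho$. If the lens data agree, then $\widetilde\rho=\rho$ by theorem~\ref{thm:global}(ii).
\end{proof}

\end{document}
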